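\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{rmk*}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cat}{\hat{\mathcal C}}
\newcommand{\art}{\mathcal C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\II}{\mathcal I}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\tY}{\widetilde Y}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
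\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Flag}{Flag}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\Aut}{Aut}

\title[The inverse problem for isolated singularities]{The inverse problem for deformation rings of isolated singularities and Murphy's law in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a germ of a complex space is the base of the semiuniversal deformation of a reduced equidimensional isolated singularity if and only if it is the germ, at a complex point, of a scheme of finite type over $\QQ$. Up to a smooth factor, every such germ already occurs for a normal surface singularity. This answers questions of Vakil and a question recorded by Greuel. Both existence results hold in mixed characteristic as well. The construction starts from the relations between elementary matrices.
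\end{abstract}

\maketitle

\section{Introduction}

Which complete local rings, or which germs of complex spaces, arise as the base of the semiuniversal deformation of an isolated singularity? Greuel \cite[\S 1.3]{Greuel} records this inverse problem as open, the expected answer being that all germs do. The strongest result known to us is Vakil's ``Murphy's law'' \cite{Vakil}: up to smooth factors, every singularity of finite type over $\ZZ$ is the deformation space of an isolated normal Cohen--Macaulay singularity of dimension three. Vakil asked \cite[\S\S 1--2]{Vakil} whether the smooth factors in his theorem can be removed, whether the law holds for isolated Cohen--Macaulay \emph{surface} singularities, and whether a transcendental germ such as $xy(y-x)(y-\pi x)=0$ can occur for an isolated singularity. Here we treat all three questions for isolated singularities.

Call a complete local ring \emph{arithmetic} if it describes the formal neighbourhood of a geometric point on a scheme of finite type over $\ZZ$; see Section~\ref{SecNot} for the precise definition.

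\begin{thm}\label{IntrThm}
Let $k$ be an algebraically closed field.
\begin{enumerate}[(i)]
\item Every arithmetic ring $R$ with residue field $k$ is the versal deformation ring of an isolated normal Cohen--Macaulay singularity over $k$.
\item For every such $R$ there is an $m$ for which $R[[t_1,\dots,t_m]]$ is the versal deformation ring of a normal surface singularity over $k$, namely of a cone over a smooth projective curve.
\item If $k=\CC$, the versal deformation ring of every reduced equidimensional isolated singularity is arithmetic.
\end{enumerate}
\end{thm}

The idea behind the construction is due to Dorobisz \cite{Dorobisz}. He solved the inverse problem for group representations by showing that the relations between elementary matrices force every deformation of the natural representation of $\SL_n(R)$, $n\geq4$, to come from a ring homomorphism. No auxiliary parameters appear in this argument. We apply it to a finitely presented group, turn the resulting representation into a configuration of linear subspaces, and blow up the configuration. A cone over the variety $X$ so obtained proves (i). For (ii) we cut $X$ down to a curve and take the cone with respect to a carefully chosen special line bundle. This cone has no deformations of negative weight, and its deformations of weight zero still remember $X$.

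The last section proves (iii). It follows that a fat point occurs as a base exactly when it is defined over $\Qbar$, and that Vakil's transcendental germ does not occur, even up to smooth factors. Two limitations should be noted. The dimension of the singularity in (i) grows with $R$. The hypotheses ``reduced'' and ``equidimensional'' in (iii) come from the algebraization theorems that we quote, and we make no claim without them.

\begin{rmk*}
The theorem of Dorobisz was found independently, in slightly lesser generality, by Eardley and Manoharmayum \cite{EM}. Universality without smooth factors was proved for abstract arrangements and for character varieties by Kapovich and Millson \cite{KM}; Rapinchuk \cite{Rapinchuk} realized affine varieties in character varieties by means of elementary groups. Particular fat points were realized as Kuranishi spaces of surfaces in \cite{BP,BBP}. Our configuration is a variant of the Dowling geometries \cite{Dowling}, which also encode finitely presented groups in \cite{KY}. Passing from configurations to blow-ups, and from projective varieties to cones, follows Vakil \cite{Vakil} and Schlessinger \cite{Sch73}. Cones over curves without deformations of negative weight go back to Mumford \cite{Mumford}. Section~\ref{SecDim2} uses Wahl's ideas on equisingular deformations \cite{Wahl76} and Gaussian maps \cite{Wahl87}.
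\end{rmk*}

\section{Notation and conventions}\label{SecNot}

Throughout, $k$ is an algebraically closed field. We put $\Lambda=k$ in characteristic zero, and let $\Lambda$ be the ring of Witt vectors of $k$ otherwise.

\subsection{Rings} Let $\cat$ be the category of complete noetherian local $\Lambda$-algebras with residue field $k$, and $\art$ its subcategory of artinian rings. For $R\in\cat$ we write $h_R$ for the functor $\Hom_{\cat}(R,-)$ on $\art$, and $t_R=h_R(k[\eps])$ for its tangent space. A \emph{small extension} is a surjection $S\to S'=S/\eps S$ in $\art$ with $\eps\neq0$ and $\eps\mm_S=0$.

A ring $R\in\cat$ is \textbf{arithmetic} if there are a finitely generated commutative ring $A$ and a homomorphism $x:A\to k$ such that $R$ is isomorphic to the completion of $A\otimes_\ZZ\Lambda$ at the kernel of $A\otimes_\ZZ\Lambda\to k$. In this case $h_R(S)$ is the set of ring homomorphisms $A\to S$ lifting $x$.

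\subsection{Matrices} The $(i,j)$-entry of a matrix $B$ is $B(i,j)$. The matrix units are $e_{ab}$, and $t_{ab}^r=I+re_{ab}$ for $a\neq b$. In a group, $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Varieties} We write $\PP(V)$ for the space of lines in $V$, and $\TT_Z$, $\omega_Z$ for the tangent and canonical sheaves of a smooth variety $Z$. Powers of line bundles are tensor powers. A subscript $S$ denotes a flat lift to $S\in\art$.

\section{Deformations of varieties and singularities}

We recall what is needed from \cite{Sch68,Sernesi,Artin76}. An experienced reader may go directly to the formulas of \S\ref{SecCones} and the lemmas of \S\ref{SecTech}.

\subsection{Versal rings} A ring $R$ is the \textbf{versal deformation ring}, or hull, of a functor $D$ on $\art$ if there is a smooth morphism $h_R\to D$ that is bijective on tangent spaces. The functors that we compare satisfy Schlessinger's conditions (H1)--(H3) and so have hulls. We use three standard facts.
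\begin{enumerate}[(F1)]
\item If $D\to D'$ is smooth, the hull of $D$ is a power series ring over that of $D'$.
\item A morphism of deformation functors which is surjective on tangent spaces and injective on compatible obstruction spaces is smooth.
\item If $H^1(Z,\mathcal F)=0$, then for every flat lift $(Z_S,\mathcal F_S)$ the group $H^1(Z_S,\mathcal F_S)$ vanishes and all sections of $\mathcal F$ lift to $\mathcal F_S$.
\end{enumerate}
The versal deformation ring of an isolated singularity is the hull of $\Def_Y$, where $Y$ is an affine neighbourhood with no other singular point. It depends only on the completed local ring. Over $\CC$ it is the completed local ring of the base of the analytic semiuniversal deformation.

\subsection{Cones}\label{SecCones} Let $Z$ be a smooth connected projective variety of positive dimension and $L$ an ample line bundle. Put
\[
Y(Z,L)=\Spec\bigoplus_{m\geq0}H^0(Z,L^m),\qquad \tY=\Spec_Z\bigoplus_{m\geq0}L^m,\qquad U=\tY\setminus Z,
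\]
where $Z\subset\tY$ is the zero section, with conormal bundle $L$. The cone $Y(Z,L)$ is normal, and $U$ is the complement of its vertex. The $\mathbb G_m$-invariant vector fields on $U$ form a vector bundle $\DD_Z$ on $Z$. It is an extension of $\TT_Z$ by $\OO_Z$, dual to $\mathcal P^1(L)\otimes L^{-1}$, where $\mathcal P^1(L)$ is the bundle of principal parts. We have
\begin{equation}\label{EqGraded}
H^i(U,\OO_U)=\bigoplus_{m\in\ZZ}H^i(Z,L^m),\qquad H^i(U,\TT_U)=\bigoplus_{m\in\ZZ}H^i(Z,\DD_Z\otimes L^m).
\end{equation}
The terms with $m\geq0$ sum to $H^i(\tY,\OO)$ and $H^i(\tY,\TT_{\tY}(-\log Z))$ respectively. The deformations of $U$, of the pair $(\tY,Z)$ and of the pair $(Z,L)$ are governed by $H^1$ and $H^2$ of $\TT_U$, $\TT_{\tY}(-\log Z)$ and $\DD_Z$.

If $Z\subset\PP(W^*)$ is an embedding with $\OO(1)|_Z=L$ and normal bundle $N_Z$, there is an exact sequence
\begin{equation}\label{EqEuler}
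0\to\DD_Z\to W^*\otimes L\to N_Z\to0 .
\end{equation}
Its first map applies a vector field to the functions $f\in W$.

\subsection{Technical lemmas}\label{SecTech}

\begin{lem}\label{LemLift}
Let $\mathcal F_S$ be a flat lift of a coherent sheaf $\mathcal F$, and suppose that all sections of $\mathcal F$ lift to $\mathcal F_S$. Then any family lifting a basis of $H^0(\mathcal F)$ is an $S$-basis of $H^0(\mathcal F_S)$. The hypothesis is preserved by base change, and by gluing over $S_1\times_{S_0}S_2$ when $S_2\to S_0$ is surjective.
\end{lem}

\begin{proof}
The family defines a map $S^{(J)}\to H^0(\mathcal F_S)$. For a small extension $S\to S'$, compare $0\to k^{(J)}\to S^{(J)}\to S'^{(J)}\to0$ with the exact sequence $0\to H^0(\mathcal F)\to H^0(\mathcal F_S)\to H^0(\mathcal F_{S'})$. Induction on the length shows that the map is bijective. Stability under base change is clear. In the gluing situation it follows that $H^0(\mathcal F_{S_2})\to H^0(\mathcal F_{S_0})$ is onto, so a lift of a section to $S_1$ extends to the fibre product.
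\end{proof}

Thus requiring that sections lift defines a subfunctor which inherits Schlessinger's conditions.

\begin{lem}\label{LemPunct}
For $Y=Y(Z,L)$, restriction identifies $\Def_Y$ with the subfunctor of $\Def_U$ consisting of the deformations to which all regular functions on $U$ lift.
\end{lem}

\begin{proof}
Normality gives $\OO(Y)=\OO(U)$. Hence $\OO(Y_S)=\OO(U_S)$ for every deformation $Y_S$, by Lemma~\ref{LemLift}. Conversely, if all functions lift to $U_S$, the same lemma shows that $\Spec\OO(U_S)$ is a deformation of $Y$. The map $U_S\to\Spec\OO(U_S)$ is an open immersion, since it is one modulo $\mm_S$ and both schemes are flat.
\end{proof}

\begin{lem}\label{LemCancel}
If $R[[u_1,\dots,u_a]]\cong R'[[v_1,\dots,v_b]]$ in $\cat$ and $\dim t_{R'}\geq\dim t_R$, then $R'$ is isomorphic to a power series ring over $R$.
\end{lem}

\begin{proof}
Call the common ring $R''$. The subspaces $t_R^*$ and $t_{R'}^*$ of $t_{R''}^*$ have codimensions $a\geq b$. Two subspaces of equal dimension have a common complement. So we can choose $w_1,\dots,w_a\in\mm_{R''}$ giving a basis modulo $t_R^*$, such that $w_1,\dots,w_b$ give a basis modulo $t_{R'}^*$. Then $R''=R[[w_1,\dots,w_a]]=R'[[w_1,\dots,w_b]]$, and it remains to divide by $(w_1,\dots,w_b)$.
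\end{proof}

\section{Elementary matrices and deformations}\label{SecGroup}

\begin{ass}\label{Ass}
Until the end of Section~\ref{SecDim2}, $R$ is the arithmetic ring attached to a fixed homomorphism $x:A\to k$.
\end{ass}

Choose a finite set $\Sigma\subset A$ containing $0$ and $1$ with the following property. A map $f$ from $\Sigma$ to a commutative ring extends uniquely to a homomorphism on $A$, provided that $f(1)=1$ and that $f$ respects all those sums and products of two elements of $\Sigma$ which again lie in $\Sigma$. To find $\Sigma$, present $A$ by finitely many relations $p_i=q_i$ between polynomials with nonnegative integer coefficients. Then take $0$, $1$, the generators, and all intermediate results in an evaluation of the $p_i$ and $q_i$ by additions and multiplications.

Let $\Gamma$ be the group with generators $\tau_{ab}^r$, where $r\in\Sigma$ and $a\neq b$ lie in $\{1,2,3,4\}$, and with relations
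\begin{align}
\tau_{ab}^r\tau_{ab}^s&=\tau_{ab}^{r+s} &&\text{if } r+s\in\Sigma,\tag{R1}\\
[\tau_{ab}^r,\tau_{bc}^s]&=\tau_{ac}^{rs} &&\text{if } a\neq c \text{ and } rs\in\Sigma,\tag{R2}\\
[\tau_{ab}^r,\tau_{cd}^s]&=1 &&\text{if } a\neq d \text{ and } b\neq c.\tag{R3}
\end{align}
It is finitely presented. A ring homomorphism $f:A\to S$ gives a representation $\rho_f:\Gamma\to\GL_4(S)$, $\tau_{ab}^r\mapsto t_{ab}^{f(r)}$. Put $\bar\rho=\rho_x$. Two lifts of $\bar\rho$ to $S$ are \emph{strictly equivalent} if they are conjugate by a matrix congruent to $I$ modulo $\mm_S$, and $\Def_{\bar\rho}(S)$ is the set of equivalence classes.

The next two statements adapt the main theorem of \cite{Dorobisz} and its proof to $\Gamma$.

\begin{lem}\label{LemNormal}
Every lift $\rho$ of $\bar\rho$ to $S\in\art$ is strictly equivalent to one with $\rho(\tau_{ab}^1)=t_{ab}^1$ for all $a\neq b$.
\end{lem}

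\begin{proof}
By induction we may take a small extension $S\to S/\eps S$ and suppose that $\rho(\tau_{ab}^1)=t_{ab}^1+\eps B_{ab}$, with $B_{ab}$ a matrix over $k$. Relation (R3) gives
\begin{equation}\label{EqComm}
B_{ab}e_{cd}-e_{cd}B_{ab}=B_{cd}e_{ab}-e_{ab}B_{cd}\qquad(a\neq d,\ b\neq c).
\end{equation}

\begin{claim}\label{Cl1}
$B_{ab}(i,j)=0$ whenever $i\neq a$ and $j\neq b$.
\end{claim}

If $i\neq j$, choose $d\notin\{a,b,j\}$ and compare the $(i,d)$-entries in \eqref{EqComm} with $c=j$. If $i=j$, let $d$ be the index outside $\{a,b,i\}$. The invertible matrices whose off-diagonal entries in row $i$ and column $i$ lie in $\eps S$ form a group, on which the $(i,i)$-entry is a character. This group contains $\rho(\tau_{ad}^1)$ and $\rho(\tau_{db}^1)$. Their commutator $\rho(\tau_{ab}^1)$ therefore has $(i,i)$-entry $1$.

\begin{claim}\label{Cl2}
There is a matrix $\Theta$ over $k$ with $B_{ab}-(e_{ab}\Theta-\Theta e_{ab})\in ke_{ab}$ for all $a\neq b$.
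\end{claim}

Suppose that $(a,b)\neq(c,d)$ in \eqref{EqComm}. By Claim~\ref{Cl1}, comparison of the $(a,d)$-entries yields
\[
B_{ab}(a,c)=-B_{cd}(b,d).
\]
Fix $b\neq c$. This equality is available for all $a\neq b$ and $d\neq c$ such that $a\neq d$ and $(a,d)\neq(c,b)$. These six pairs $(a,d)$ are the edges of a hexagon on the three values of $a$ and the three values of $d$. So all the entries involved have a common value $\Theta(b,c)$. Give $\Theta$ zero diagonal. Then $B_{ab}(a,j)=\Theta(b,j)$ for $j\neq b$, and $B_{ab}(i,b)=-\Theta(i,a)$ for $i\neq a$. Together with Claim~\ref{Cl1} this proves Claim~\ref{Cl2}.

After conjugation by $I+\eps\Theta$ we have $\rho(\tau_{ab}^1)=t_{ab}^{u_{ab}}$ with $u_{ab}\in1+\eps S$. A further conjugation by $\operatorname{diag}(1,u_{12},u_{13},u_{14})$ makes all $u_{1b}$ equal to $1$. By (R2) we have $u_{ab}u_{bc}=u_{ac}$ for distinct $a,b,c$, so all $u_{ab}$ equal $1$.
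\end{proof}

\begin{prop}\label{PropGroup}
The map $f\mapsto\rho_f$ is an isomorphism $h_R\to\Def_{\bar\rho}$.
\end{prop}

\begin{proof}
A matrix conjugating $\rho_f$ to $\rho_g$ commutes with all $t_{ab}^1$. It is therefore scalar, and $f=g$.

Now let $\rho$ be normalized as in Lemma~\ref{LemNormal}. By (R3), $\rho(\tau_{ab}^r)$ commutes with every $e_{cd}$ such that $c\neq b$, $d\neq a$ and $c\neq d$. Hence its off-diagonal entries vanish outside row $a$ and outside column $b$, and its diagonal entries are all equal. That is, $\rho(\tau_{ab}^r)$ is a scalar multiple of an elementary matrix of type $(a,b)$. The relation $\tau_{ab}^r=[\tau_{ac}^r,\tau_{cb}^1]$ shows that the scalar is $1$. Write $\rho(\tau_{ab}^r)=t_{ab}^{f_{ab}(r)}$.

Relation (R2) with one exponent equal to $1$ gives $f_{ab}=f_{ac}=f_{bc}$ for distinct $a,b,c$. So $f=f_{ab}$ is independent of the indices. By (R1), (R2) and the choice of $\Sigma$, it extends to a homomorphism $A\to S$. This homomorphism lifts $x$, and $\rho=\rho_f$.
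\end{proof}

\section{From representations to projective varieties}

\subsection{A configuration of subspaces}

Choose a finite connected simplicial complex of dimension at most $2$, with at least three vertices and with fundamental group $\Gamma$. The representation $\bar\rho$ defines a local system on it. This consists of a $4$-dimensional space $V_v$ for each vertex $v$, and isomorphisms $g_{uv}=g_{vu}^{-1}:V_v\to V_u$ for each edge, with $g_{uv}g_{vw}=g_{uw}$ on each triangle. Deformations of the local system are the same as deformations of $\bar\rho$.

In $V=\bigoplus_vV_v$ we consider the following subspaces.
\begin{itemize}
\item The \emph{small} subspaces $P_i$, of dimension $4$, are the $V_v$ and, for each edge, the graph $G_{uv}=\{y-g_{uv}y\mid y\in V_v\}$.
\item The \emph{large} subspaces $Q_j$, of dimension $8$, are $Q_{uv}=V_u\oplus V_v$ for each edge and $Q_{uvw}=G_{uv}+G_{vw}+G_{uw}$ for each triangle.
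\end{itemize}

\begin{lem}\label{LemConf}
Distinct small subspaces meet in $0$. A small subspace either lies in a given large one or meets it in $0$. Distinct large subspaces meet in $0$ or in a small subspace.
\end{lem}

\begin{proof}
The support of a vector is the set of vertices at which it has a nonzero component. A nonzero vector of $V_v$ has support $\{v\}$, and one of $G_{uv}$ has support $\{u,v\}$. The space $Q_{uvw}$ is the kernel of the map $(y_u,y_v,y_w)\mapsto y_u+g_{uv}y_v+g_{uw}y_w$ on $V_u\oplus V_v\oplus V_w$. So none of its vectors is supported on a single vertex, and those supported on an edge lie in the graph belonging to that edge. Comparing supports gives all the assertions.
\end{proof}

Let $\Conf(S)$ be the set of systems of direct summands $P_{i,S},Q_{j,S}$ of $V_S=S^{\dim V}$ which lift the $P_i,Q_j$ and satisfy $P_{i,S}\subset Q_{j,S}$ whenever $P_i\subset Q_j$. Systems are taken up to automorphisms of $V_S$ reducing to the identity.

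\begin{lem}\label{LemConfRho}
$\Conf\cong\Def_{\bar\rho}$.
\end{lem}

\begin{proof}
In any such system $V_S=\bigoplus V_{v,S}$, and comparison of ranks gives $Q_{uv,S}=V_{u,S}\oplus V_{v,S}$ and $Q_{uvw,S}=G_{uv,S}\oplus G_{vw,S}$. The module $G_{uv,S}\subset Q_{uv,S}$ is the graph of $-g_{uv,S}$ for a unique lift $g_{uv,S}$ of $g_{uv}$. The remaining inclusion $G_{uw,S}\subset Q_{uvw,S}$ is equivalent to $g_{uv,S}\,g_{vw,S}=g_{uw,S}$. Thus the systems, and the isomorphisms between them, correspond to deformations of the local system and their isomorphisms.
\end{proof}

\subsection{The blow-up}

Let $X_1$ be the blow-up of $\PP(V)$ along the disjoint linear spaces $\PP(P_i)$. By Lemma~\ref{LemConf}, the strict transforms $\widetilde Q_j$ of the $\PP(Q_j)$ are smooth, pairwise disjoint and transversal to the exceptional divisors. Let $X$ be the blow-up of $X_1$ along all the $\widetilde Q_j$.

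\begin{prop}\label{PropX}
The variety $X$ is smooth and projective of dimension $d\geq4$, it has $H^i(X,\OO_X)=0$ for $i>0$, and $\Def_X\cong h_R$.
\end{prop}

\begin{proof}
Only the last assertion needs proof. By Proposition~\ref{PropGroup} and Lemma~\ref{LemConfRho} it suffices to show that $\Conf\cong\Def_X$. Performing the two blow-ups over $S$, along centres which are smooth over $S$, defines a map $\Conf\to\Def_X$. We construct its inverse.

Let $\pi:X\to\PP(V)$ be the projection and $H=\pi^*\OO(1)$. Let $E_i\subset X$ be the preimage of $\PP(P_i)$ and $F_j$ the preimage of $\widetilde Q_j$. Let $Z$ be one of $X$, $E_i$, $F_j$, or $E_i\cap F_j$ with $P_i\subset Q_j$, and let $V_Z$ be $V$, $P_i$, $Q_j$ or $P_i$ accordingly. The map $Z\to\PP(V_Z)$ is a composition of projective bundles and blow-ups along smooth centres. Hence
\[
H^0(Z,H)=V_Z^*,\qquad H^1(Z,H)=0 .
\]
The normal bundle of $F_j$ has no cohomology, being $\OO(-1)$ on the fibres of a projective bundle of positive relative dimension. The same holds for the exceptional divisors of $X_1$, and hence for their blow-ups $E_i$, whose normal bundles are obtained by pullback.

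Let $X_S$ be a deformation of $X$. By the last remark, $E_i$ and $F_j$ lift uniquely to relative Cartier divisors. Their intersections are flat, so each $Z$ has a lift $Z_S$. The bundle $H$ has a lift $H_S$, unique up to isomorphism. By (F3) and Lemma~\ref{LemLift}, $H^0(Z_S,H_S)$ is a free module lifting $V_Z^*$. Identify $H^0(X_S,H_S)$ with $V_S^*$. This gives $\pi_S:X_S\to\PP(V_S)$, unique up to the automorphisms allowed in $\Conf$.

The surjection $V_S^*\to H^0(Z_S,H_S)$ defines a direct summand $V_{Z,S}\subset V_S$, and inclusions among the $Z$ give inclusions among these summands. Let $P_{i,S}$ and $Q_{j,S}$ be the summands belonging to $E_i$ and $F_j$. If $P_i\subset Q_j$, the summand belonging to $E_i\cap F_j$ lies in both, and it equals $P_{i,S}$ by comparison of ranks. We obtain a map $\Def_X\to\Conf$, clearly left inverse to the first map.

It remains to see that $X_S$ is the blow-up of its own configuration. The linear forms vanishing on $P_{i,S}$ give sections of $H_S(-E_{i,S})$. They generate this sheaf modulo $\mm_S$, hence over $S$. So $\pi_S$ factors through the first blow-up $X_{1,S}$.

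The linear forms vanishing on $Q_{j,S}$, divided by the equations of the exceptional divisors with $P_i\subset Q_j$, cut out $\widetilde Q_{j,S}$ in $X_{1,S}$. These quotients vanish on $F_{j,S}$, because the local equations of the $E_{i,S}$ are not zero divisors on $F_{j,S}$. By Nakayama's lemma they generate the ideal of $F_{j,S}$. So $X_S$ maps to the second blow-up. This map of flat $S$-schemes is an isomorphism modulo $\mm_S$, hence an isomorphism.
\end{proof}

\section{Realization without smooth factors}

Fix a very ample line bundle $M$ on $X$ with the following properties, where $\II_\Delta$ is the ideal of the diagonal in $X\times X$.
\begin{enumerate}[(V1)]
\item $H^i(X,M^j)=0$ for $0<i<d$ and all $j\in\ZZ$.
\item $H^i(X,\TT_X\otimes M^j)=0$ for $0<i<d$ and $j\neq0$.
\item $H^1\big(X\times X,\ \II_\Delta^2\otimes(M^u\boxtimes(\omega_X\otimes M^v))\big)=0$ for all $u,v\geq1$.
\item $M\otimes\omega_X$ and $M\otimes\omega_X^{-1}$ are ample, and the degree $(M^d)$ is at least $\dim t_R$.
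\end{enumerate}
Every sufficiently high power of an ample bundle will do. For (V1) and (V2) use Serre vanishing, Serre duality and $H^i(\OO_X)=0$. For (V3) use Fujita's theorem \cite{Fujita}: the higher cohomology of a coherent sheaf twisted by a sufficiently high power of an ample bundle vanishes, and continues to vanish after any further nef twist. Conditions (V3) and (V4) are needed only in the next section.

\begin{thm}\label{ThmExact}
The cone $Y=Y(X,M)$ is normal and Cohen--Macaulay, it is smooth outside the vertex, and its versal deformation ring is $R$.
\end{thm}

\begin{proof}
The Cohen--Macaulay property is equivalent to (V1). On any deformation $X_S$ the bundle $M$ has a unique lift $M_S$. By (V1), (F3) and Lemma~\ref{LemLift}, the ring $\bigoplus_mH^0(X_S,M_S^m)$ is a deformation of $\OO(Y)$. This defines $\Def_X\to\Def_Y$.

Consider the composite with the inclusion $\Def_Y\subset\Def_U$ of Lemma~\ref{LemPunct}. We have $H^i(X,\DD_X)=H^i(X,\TT_X)$ for $i=1,2$, and $H^1(X,\DD_X\otimes M^m)=0$ for $m\neq0$. By \eqref{EqGraded}, the composite is bijective on tangent spaces and injective on obstruction spaces. So it is smooth, by (F2). Hence $h_R=\Def_X\to\Def_Y$ is also smooth and bijective on tangent spaces.
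\end{proof}

\section{Dimension two}\label{SecDim2}

By Bertini's theorem there are sections $s_1,\dots,s_{d-1}$ of $M$ cutting out a smooth curve $C\subset X$. Put
\[
L=M^{d-2},\qquad W=H^0(X,L),\qquad C\subset X\subset\PP=\PP(W^*).
\]
The bundles $\DD_X$, $\DD_C$ and the normal bundles $N_X$, $N_C$ now refer to $L$ and to these embeddings.

\begin{thm}\label{ThmSurf}
The curve $C$ is connected, and the versal deformation ring of the normal surface singularity $Y=Y(C,L)$ is a power series ring over $R$.
\end{thm}

The exponent $d-2$ is chosen to meet three requirements. It exceeds $1$, so the equations of $C$ in $X$ have no perturbations of negative weight. It is less than $d-1$, so $L|_C$ is special and can detect $X$. Twice the exponent exceeds $d-1$, so the higher powers of $L|_C$ are nonspecial. Indeed, $\omega_C=(\omega_X\otimes M^{d-1})|_C$ and $d\geq4$, so (V4) gives
\begin{equation}\label{EqDeg}
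\deg L|_C<\deg\omega_C,\qquad H^1(C,L^m)=0\quad\text{for }m\geq2 .
\end{equation}

\subsection{Vanishing results}

Let $\II_C\subset\OO_X$ be the ideal of $C$.

\begin{lem}\label{LemVan}
\begin{enumerate}[(i)]
\item $H^1(X,\II_C\otimes M^j)=0$ for all $j$. In particular, $C$ is connected and $W\to H^0(C,L)$ is onto.
\item $H^1(X,\II_C\otimes N_X\otimes L^m)=0$ for all $m\leq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The Koszul resolution of $\II_C$ shows that, for a vector bundle $\mathcal F$, the group $H^1(\II_C\otimes\mathcal F)$ vanishes as soon as $H^i(\mathcal F\otimes M^{-i})=0$ for $1\leq i\leq d-1$. So (i) follows from (V1).

For (ii) we must show that $H^i(N_X\otimes M^j)=0$ for $1\leq i\leq d-1$ and $j=m(d-2)-i$. Note that $j\leq-i$. By \eqref{EqEuler} and (V1), this group is the kernel of
\[
H^{i+1}(\DD_X\otimes M^j)\to W^*\otimes H^{i+1}(L\otimes M^j).
\]
If $i<d-1$, the source vanishes by (V1) and (V2). If $i=d-1$, put $v=-j-(d-2)$, so that $v\geq1$. The Serre dual of the map is then
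\[
W\otimes H^0(\omega_X\otimes M^v)\to H^0\big(\mathcal P^1(L)\otimes\omega_X\otimes M^v\big).
\]
This is the restriction of sections of $L\boxtimes(\omega_X\otimes M^v)$ from $X\times X$ to the subscheme defined by $\II_\Delta^2$. It is onto by (V3).
\end{proof}

\begin{lem}\label{LemNeg}
Let $m<0$ and $\eta\in H^1(C,\DD_C\otimes L^m)$. If $\eta(f)=0$ in $H^1(C,L^{m+1})$ for all $f\in H^0(C,L)$, then $\eta=0$.
\end{lem}

\begin{proof}
By \eqref{EqEuler} it suffices to prove that $W^*\otimes H^0(C,L^{m+1})\to H^0(C,N_C\otimes L^m)$ is onto. The kernel of $N_C\to N_X|_C$ is a direct sum of copies of $M|_C$, and $M\otimes L^m$ has negative degree on $C$. Hence $H^0(C,N_C\otimes L^m)$ injects into $H^0(C,N_X\otimes L^m)$. It is thus enough to observe that both maps
\[
W^*\otimes H^0(X,L^{m+1})\to H^0(X,N_X\otimes L^m)\to H^0(C,N_X\otimes L^m)
\]
are onto. The first is onto because $H^1(X,\DD_X\otimes L^m)=0$ by (V1) and (V2). The second is onto by Lemma~\ref{LemVan}(ii).
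\end{proof}

\subsection{Deformations of weight zero}

Let $\Lin$ be the functor of those deformations $(C_S,L_S)$ of $(C,L|_C)$ to which all sections of $L|_C$ lift. Let $\Hilb_X$, $\Hilb_C$ and $\Flag$ be the functors of flat lifts, inside $\PP_S$, of $X$, of $C$ and of the pair $C\subset X$. Since $W\to H^0(C,L)$ is onto, $\Hilb_C$ maps to $\Lin$.

\begin{prop}\label{PropZero}
All the morphisms in the diagram
\[
\Def_X\longleftarrow\Hilb_X\longleftarrow\Flag\longrightarrow\Hilb_C\longrightarrow\Lin
\]
are smooth.
\end{prop}

\begin{proof}
We check the lifting property along a small extension $S\to S'$, going from left to right.

Given $X_{S'}\subset\PP_{S'}$ and an abstract lift $X_S$, the line bundle $\OO(1)$ extends to $X_S$ because $H^2(\OO_X)=0$. Its sections extend because $H^1(X,L)=0$. So the embedding extends.

Next suppose that $C_{S'}\subset X_{S'}$ and $X_S$ are given. Lift $M$ to $X_S$. By Lemma~\ref{LemVan}(i) and (F3), the $s_i$ lift to sections of $M_{S'}$ vanishing on $C_{S'}$. These generate the ideal of $C_{S'}$, by flatness and Nakayama's lemma. They extend to $X_S$ by (V1), and there they cut out a flat lift of $C_{S'}$.

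Now suppose that $C_{S'}\subset X_{S'}$ and $C_S\subset\PP_S$ are given. Locally, $X_{S'}$ is defined by a regular sequence lying in the ideal of $C_{S'}$. Lifting this sequence to the ideal of $C_S$ gives a local flat lift of $X_{S'}$ containing $C_S$. Such local lifts form a torsor under $\II_C\otimes N_X$. It has a global section by Lemma~\ref{LemVan}(ii) with $m=0$.

Finally, let $(C_S,L_S)\in\Lin(S)$ and let an embedding over $S'$ be given. By Lemma~\ref{LemLift}, the map $H^0(L_S)\to H^0(L_{S'})$ is onto. So the embedding extends.
\end{proof}

\subsection{All deformations}

Let $\tY$ and $U$ be as in \S\ref{SecCones}, for $Z=C$. Let $\Eq$ be the functor of those deformations $(\tY_S,C_S)$ of $(\tY,C)$ to which all regular functions on $\tY$ lift. By Lemma~\ref{LemPunct}, restriction to $U$ gives a morphism $\Eq\to\Def_Y$.

Two observations will be used. First, the deformations of the pair $(\tY,C)$ are unobstructed, since $\tY$ is affine over a curve. Second, $H^0(C_S,\OO)=S$. So if a function $f\in H^0(C,L)\subset\OO(\tY)$ lifts to $\tY_S$, then after subtracting a constant it has a lift vanishing on $C_S$.

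\begin{prop}\label{PropAll}
Taking the conormal bundle of $C_S$ defines a smooth morphism $\Eq\to\Lin$. The morphism $\Eq\to\Def_Y$ is also smooth.
\end{prop}

\begin{proof}
The morphism $\Def_{(\tY,C)}\to\Def_{(C,L)}$ is smooth by (F2), because on tangent spaces it is the projection of $\bigoplus_{m\geq0}H^1(\DD_C\otimes L^m)$ to the summand $m=0$. For the first assertion it suffices to show that $\Eq$ is the preimage of $\Lin$.

Let $\mathcal J$ be the ideal of $C_S$ in $\tY_S$, and put $L_S=\mathcal J/\mathcal J^2$. If all functions lift, the second observation shows that all sections of $L$ lift to $L_S$. Conversely, suppose that all sections of $L$ lift. By \eqref{EqDeg},
\[
H^1(\tY,\OO(-2C))=\bigoplus_{m\geq2}H^1(C,L^m)=0 .
\]
By (F3), the functions vanishing to order two along $C$ lift, and $H^1(\mathcal J^2)=0$. Hence $H^0(\mathcal J)\to H^0(L_S)$ is onto. It follows that all functions on $\tY$ lift.

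For the second assertion, take a small extension $S\to S'$, an element $(\tY_{S'},C_{S'})$ of $\Eq(S')$, and a lift $U_S$ of $U_{S'}$ to which all functions lift. Choose any lift $(\tY_S,C_S)$ of the pair. Its restriction to $U$ differs from $U_S$ by a class
\[
\eta=\sum_m\eta_m\in H^1(U,\TT_U)=\bigoplus_{m\in\ZZ}H^1(C,\DD_C\otimes L^m).
\]

Let $f\in H^0(C,L)$, and lift it to a function $f'$ on $\tY_{S'}$ vanishing on $C_{S'}$. The obstruction to extending $f'$ to a section of the ideal of $C_S$ is a class
\[
o(f')\in H^1(\tY,\OO(-C))=\bigoplus_{j\geq1}H^1(C,L^j).
\]
The obstruction to extending $f'$ to $U_S$ is therefore $o(f')\pm\eta(f)\in H^1(U,\OO_U)$. It vanishes, by Lemma~\ref{LemLift}. Looking at the components of degree $j\leq0$, we find that $\eta_m(f)=0$ for all $m<0$. Since $f$ was arbitrary, Lemma~\ref{LemNeg} gives $\eta_m=0$ for $m<0$.

Thus $\eta$ comes from $H^1(\tY,\TT_{\tY}(-\log C))$, and we can modify $(\tY_S,C_S)$ so that it restricts to $U_S$. Now every function on $\tY_{S'}$ extends to $U_S$. It then extends to $\tY_S$ as well, because $H^1(\tY,\OO)\to H^1(U,\OO)$ is injective. So the modified pair lies in $\Eq(S)$.
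\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmSurf}]
Let $R'$ be the hull of $\Def_Y$. Propositions~\ref{PropX}, \ref{PropZero} and \ref{PropAll} give smooth morphisms
\[
h_R\longleftarrow\Flag\longrightarrow\Lin\longleftarrow\Eq\longrightarrow\Def_Y .
\]
By (F1), some power series ring over $R$ is isomorphic to some power series ring over $R'$. In view of Lemma~\ref{LemCancel}, it remains to check that $\dim t_{R'}\geq\dim t_R$.

The classes in $H^1(C,\DD_C\otimes L)$ give first order deformations of $(\tY,C)$ which induce the trivial deformation of $(C,L)$. They therefore lie in $\Eq(k[\eps])$, and by \eqref{EqGraded} and Lemma~\ref{LemPunct} they inject into $t_{R'}$. This space surjects onto $H^1(C,\TT_C\otimes L)$. If $g$ is the genus of $C$, Riemann--Roch, \eqref{EqDeg} and (V4) give
\[
\dim t_{R'}\geq3g-3-\deg L|_C>\tfrac12\deg L|_C=\tfrac{d-2}{2}(M^d)\geq\dim t_R .\qedhere
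\]
\end{proof}

\begin{rmk}
To remove the smooth factor from Theorem~\ref{IntrThm}(ii) for $R=k=\CC$ is to find a rigid normal surface singularity. We know of no such example, and our method does not provide one.
\end{rmk}

\section{The converse over the complex numbers}

In this section $k=\CC$. A germ of a complex space is called arithmetic if its completed local ring is arithmetic. Formally isomorphic germs are isomorphic \cite{Artin68}. So a germ is arithmetic exactly when it is isomorphic to the germ, at a complex point, of a scheme of finite type over $\QQ$. One may equally say $\Qbar$ here: such a scheme descends to a number field, and can then be regarded as a $\QQ$-scheme.

We use the following known results.
\begin{enumerate}[(A)]
\item A reduced equidimensional isolated complex singularity is isomorphic to a germ of an affine algebraic variety \cite[Theorem 3.8]{Artin69}.
\item The formal semiuniversal deformation of such a singularity on an affine $\Qbar$-variety is algebraizable. That is, it is induced by a flat morphism $\mathcal Z\to B$ of $\Qbar$-schemes of finite type, at a point $z_0$ over a point $b_0\in B(\Qbar)$ \cite{Elkik,Artin76}.
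\item A formally versal analytic deformation of an isolated singularity is versal. The base of a versal deformation is the product of the semiuniversal base with a smooth germ. For a flat morphism whose singular locus is finite over the base, the set of points of the base at which it is versal for the multigerm of singular points of the fibre is open. See \cite{Flenner} and \cite[\S II.1.3]{GLS}.
\end{enumerate}

\begin{lem}\label{LemSlice}
If $(G,0)\times(\CC^m,0)$ is arithmetic, then so is $(G,0)$.
\end{lem}

\begin{proof}
Identify the product with $(B,b)$, where $B\subset\mathbb A^N$ is defined over $\Qbar$. The subgerm $\{0\}\times\CC^m$ is smooth, so some $m$ of the coordinates, say $x_1,\dots,x_m$, are local coordinates on it. Choose a nearby point $b'$ of this subgerm at which all the values $c_i=x_i(b')$ are algebraic. By the inverse function theorem, the projection to $G$ together with $x_1,\dots,x_m$ identifies $(B,b')$ with $(G,0)\times(\CC^m,c)$. Hence $(G,0)$ is the germ at $b'$ of the $\Qbar$-scheme $B\cap\{x_1=c_1,\dots,x_m=c_m\}$.
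\end{proof}

\begin{thm}\label{ThmConverse}
The semiuniversal base of a reduced equidimensional isolated complex singularity is arithmetic.
\end{thm}

\begin{proof}
We may suppose that the germ is singular. By (A) it is the germ at $0$ of an affine variety with no other singular point. Spread this variety out to a flat family $\mathcal Y\to T$ over an integral affine $\Qbar$-variety, with a section denoted by $0$. The given variety is the fibre over a point $t\in T(\CC)$ lying above the generic point. After shrinking $T$, all fibres are reduced, equidimensional, and singular exactly at $0$.

The complex points above the generic point form one orbit under $\Aut(\CC/\Qbar)$. This orbit is dense in $T(\CC)$ for the classical topology, since its complement is a countable union of proper subvarieties. The versal rings of the corresponding fibres are conjugate to each other, and a conjugate of an arithmetic ring is arithmetic. So it suffices to treat any one point $t'$ of the orbit.

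Choose $s\in T(\Qbar)$ and apply (B) to $(\mathcal Y_s,0)$. Formal versality is preserved by extension of the ground field. By (C), the analytic germ of $\mathcal Z\to B$ at $z_0$ is therefore versal. Hence the germ of $\mathcal Y\to T$ at $(0,s)$ is its pullback along a map $\varphi:(T,s)\to(B,b_0)$.

Take an analytic representative of $\mathcal Z\to B$ whose singular locus is finite over the base and meets the central fibre only in $z_0$. Let $t'$ be a point of the orbit close to $s$, and put $b=\varphi(t')$. All singular points of $\mathcal Z_b$ are close to $z_0$, so they lie in the part of $\mathcal Z_b$ that is identified with an open subset of $\mathcal Y_{t'}$. Consequently $\mathcal Z_b$ has exactly one singular point, and its germ there is $(\mathcal Y_{t'},0)$. By (C), the arithmetic germ $(B,b)$ is the product of the semiuniversal base of $(\mathcal Y_{t'},0)$ with a smooth germ. Lemma~\ref{LemSlice} concludes the proof.
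\end{proof}

Theorems~\ref{ThmExact}, \ref{ThmSurf} and \ref{ThmConverse} are the three parts of Theorem~\ref{IntrThm}. We end with the resulting answer to the analytic question.

\begin{cor}
For a germ $(G,0)$ of a complex space the following are equivalent.
\begin{enumerate}[(a)]
\item $(G,0)$ is arithmetic.
\item $(G,0)$ is the semiuniversal base of a reduced equidimensional isolated singularity.
\item $(G,0)\times(\CC^m,0)$ is the semiuniversal base of a normal surface singularity, for some $m$.
\end{enumerate}
If $0$ is an isolated singular point of $G$, for instance if $G$ is a nonreduced fat point, these conditions hold if and only if $(G,0)$ is isomorphic to the germ of a $\Qbar$-scheme of finite type at a $\Qbar$-point. In particular, no reduced equidimensional isolated singularity has a semiuniversal base that agrees up to smooth factors with $xy(y-x)(y-\pi x)=0$.
\end{cor}

\begin{proof}
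The equivalence follows from Theorem~\ref{IntrThm} and Lemma~\ref{LemSlice}. The singular locus of a $\Qbar$-scheme is defined over $\Qbar$, so its isolated points are $\Qbar$-points. This proves the second assertion. The $j$-invariant of the four lines $xy(y-x)(y-\pi x)=0$ is transcendental, so their union is not arithmetic at the origin. By Lemma~\ref{LemSlice}, neither is any germ that agrees with it up to smooth factors.
\end{proof}

\end{document}
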